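\documentclass[10pt, reqno]{amsart}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The exceptional residues for primes in progressions beyond the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the primes up to $X$ have level of distribution $17/33$, with absolute values, all moduli and any logarithmic saving, in every residue $|a|\leq X$ apart from $(\log X)^{O(1)}$ exceptions. This is unconditional. Under the generalized Riemann hypothesis the same method reaches moduli $X^{25/33-\eps}$ among the multiples of a prescribed integer. It gives the Linnik exponent $33/25$ for almost all such multiples, again outside a very small set of residues.
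\end{abstract}

\section{Introduction}

Goldbach's problem and the problem of the least prime in a progression both depend on the distribution of primes to large moduli. Let $E(X)$ count the even integers up to $X$ that are not a sum of two primes, and let $P(q,a)$ be the least prime congruent to $a$ modulo $q$, where $(a,q)=1$.

Building on Pintz \cite{Pintz2018} and Heath-Brown \cite{HB}, Zhao \cite{Zhao} gave the bounds $E(X)\ll X^{7/10}$ and $P(q,a)\ll q^5$ by estimating sums over zeros near $\sigma=1$. Such zeros have since been excluded by the zero-free half-plane $\sigma>7/8$ of OpenAI \cite{OAI}. With this input Pintz and Alth\"ofer \cite{PA} obtained $E(X)\ll X^{7/12+\eps}$, and Li and Liu \cite{LL} obtained $E(X)\ll X^{1/2+\eps}$. A proof of the generalized Riemann hypothesis (GRH) for Dirichlet $L$-functions has also been announced, as reported in \cite{Pintz2026}. We have not examined it, so we state GRH as a hypothesis wherever it is used.

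GRH gives $P(q,a)\ll q^{2+\eps}$, but it gives no asymptotic formula for
\[
\psi(X;q,a)=\sum_{n\leq X,\ n\equiv a\ (\mathrm{mod}\ q)}\Lambda(n)
\]
when $q>X^{1/2}$. The Bombieri--Vinogradov theorem stops at the same point. Even for one fixed $a$, the estimate
\begin{equation}\label{eq:BV}
\sum_{\substack{q\leq X^{\vartheta}\\(q,a)=1}}\Big|\psi(X;q,a)-\frac{X}{\phi(q)}\Big|\leq \frac{X}{(\log X)^A}\qquad (A\text{ arbitrary})
\end{equation}
is, as far as we know, open for every $\vartheta>1/2$. The theorems of Bombieri, Friedlander and Iwaniec \cite{BFI} and of Maynard \cite{Maynard} pass the square root by using special weights, by restricting the factorization of $q$, or by accepting a weaker saving. The dilation graph method \cite{OAI2,Shifted} reaches much larger moduli for a fixed residue, with a special weight on the quotient $(n-a)/q$.

In this paper we treat \eqref{eq:BV} as an exceptional set problem in $a$. The large sieve allows about $X^{2\vartheta-1}$ bad classes to each modulus. We show that only a power of $\log X$ many residues can fail.

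\begin{theorem}\label{thm:1}
Let $A>0$ and $\vartheta<17/33$, and let $X$ be a large integer. Then \eqref{eq:BV} holds for all integers $|a|\leq X$ with $O_{A,\vartheta}((\log X)^{2A+5})$ exceptions.
\end{theorem}

The range of $a$ includes the residues arising in Goldbach's problem, where one sifts the numbers $a-p$ with $a\asymp X$.

Theorem \ref{thm:1} reduces to an inequality for arbitrary sequences. Let $c_d$ be the Ramanujan sum, so that
\begin{equation}\label{eq:ram}
1_{q\mid m}=\frac1q\sum_{d\mid q}c_d(m).
\end{equation}
Let $f$ be a complex sequence supported on $1\leq n\leq N$. We regard the terms $d\leq P$ as the main term and put
\begin{equation}\label{eq:D}
D(a)=\sum_{q\leq Q}\Bigg|\sum_{\substack{n\equiv a\ (\mathrm{mod}\ q)\\ n\neq a}}f(n)-\frac1q\sum_{\substack{d\mid q\\ d\leq P}}\sum_n f(n)c_d(n-a)\Bigg|.
\end{equation}

\begin{theorem}\label{thm:2}
Let $N\geq 3$, $1\leq P\leq Q\leq N^{2/3}$ and $PQ\leq N$. Let $\mathcal A$ be any set of integers in $[-N,N]$. Then for every $\eta>0$,
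\begin{equation}\label{eq:main}
\sum_{a\in\mathcal A}D(a)^2\ll_\eta\Big(N(\log N)^3+|\mathcal A|N^\eta\Big(\frac NP+N^{\frac3{20}}Q^{\frac{33}{20}}\Big)\Big)\sum_n|f(n)|^2.
\end{equation}
\end{theorem}

No multiplicative structure is required of $f$. Roughly speaking, any positive level of distribution of a dense sequence improves itself to $17/33$ once a few residues are discarded. We can therefore apply the result inside a progression so thin that GRH barely detects its primes.

Let $k\geq1$ and $b\geq0$ be coprime integers, and let $N$ be an integer with $b+kN\leq X$. For an integer $\alpha$ put
\begin{equation}\label{eq:S}
E_\alpha(r)=\sum_{\substack{1\leq n\leq N\\ n\equiv\alpha\ (\mathrm{mod}\ r)}}\Lambda(b+kn)-\frac{kN}{\phi(kr)},\qquad
S_\alpha(Y)=\sum_{\substack{r\leq Y\\ (r,\,b+k\alpha)=1}}|E_\alpha(r)|.
\end{equation}
Thus $E_\alpha(r)$ is the error for the class $b+k\alpha$ modulo $kr$ in the interval $(b,b+kN]$.

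\begin{theorem}\label{thm:3}
Assume GRH. Let $0<\eps\leq 1/10$, $X\geq X(\eps)$, $N\geq X^{1/2+\eps}$ and $X^{-\eps/6}\leq\delta\leq1$. Then
\[
S_\alpha\big(N^{\frac{17}{33}-\eps}\big)\leq\delta N
\]
for all integers $|\alpha|\leq N$ with $O_\eps(\delta^{-2}(\log X)^5)$ exceptions, uniformly in $k$ and $b$.
\end{theorem}

For $k=1$ this is a theorem of Bombieri--Vinogradov type in every interval of length $X^{1/2+\eps}$. For $k$ near $X^{1/2}$ the moduli $kr$ approach $X^{25/33}$, which leads to the following.

\begin{theorem}\label{thm:4}
Assume GRH. Let $0<\eps\leq1$, $k\geq k(\eps)$, $(b,k)=1$ and $k^{-\eps/30}\leq\delta\leq1$. Put $K=k^{17/33}$. Apart from $O_\eps(\delta^{-2}(\log k)^5)$ exceptions, every $a\equiv b\pmod k$ with $|a|\leq k^2$ satisfies
\[
P(kr,a)\leq (kr)^{\frac{33}{25}+\eps}
\]
for all but $4\delta K$ of the integers $r\in(K,2K]$ coprime to $a$.
\end{theorem}

These results fall short of the two original problems. They do not lower the bound for $E(X)$, nor Linnik's constant for all moduli and classes. The proof also cannot certify that any specified residue is non-exceptional.

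The idea is that a failure at $a$ makes $f$ correlate with a divisor sum in $n-a$, and that divisor sums attached to different residues are nearly orthogonal. Counting large values in this way is the method of Hal\'asz and Montgomery. The orthogonality comes from the bound of Bettin and Chandee \cite{BC} for Kloosterman fractions. Such bounds, and their use for determinant equations, go back to Duke, Friedlander and Iwaniec \cite{DFI}.

The closest published work known to us is that of Green \cite{Green}, Granville and Shao \cite{GS}, and Fouvry and Radziwi\l\l\ \cite{FR}. They fix the residue and compare dilates of a divisor sum, which requires $f$ to have a short multiplicative factor. The exponent $17/33$ already occurs in \cite{FR} and \cite{BCR}. We compare translates instead, so no such factor is needed.

Section \ref{sec:pre} collects the tools. Section \ref{sec:sums} estimates the correlations of divisor sums, and Section \ref{sec:proof} proves the four theorems.

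\section{Preliminary results}\label{sec:pre}

We write $e(x)=e^{2\pi ix}$ and $L=\log N$. For $h\neq0$, $\tau(h)$ is the number of positive divisors of $h$. Implied constants may depend on $\eta$ and $\eps$.

The first tool is Bombieri's form of Bessel's inequality.

\begin{lemma}\label{lem:bessel}
For vectors $g,H_1,\dots,H_R$ and a positive semidefinite Hermitian form $\ip{\cdot}{\cdot}$,
\[
\sum_i|\ip{H_i}{g}|^2\leq\|g\|^2\max_i\sum_j|\ip{H_i}{H_j}|.
\]
\end{lemma}

\begin{proof}
Put $z_i=\overline{\ip{H_i}{g}}$ and $Z=\sum|z_i|^2$. Then $Z=\ip{\sum z_iH_i}{g}$, so
\[
Z^2\leq\|g\|^2\sum_{i,j}|z_iz_j||\ip{H_i}{H_j}|.
\]
Now use $2|z_iz_j|\leq|z_i|^2+|z_j|^2$.
\end{proof}

The second is \cite[Theorem 1]{BC}.

\begin{lemma}\label{lem:BC}
Let $x_u,y_v,z_l$ be supported on $[U/2,U]$, $[V/2,V]$, $[M/2,M]$ respectively, and let $t\neq0$ be an integer. Write $\bar u$ for the inverse of $u$ modulo $v$. Then
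\begin{multline*}
\sum_{\substack{u,v,l\\(u,v)=1}}x_uy_vz_l\,e\Big(\frac{tl\bar u}{v}\Big)\ll\|x\|_2\|y\|_2\|z\|_2\Big(1+\frac{|t|M}{UV}\Big)^{\frac12}\\
\times\Big((MUV)^{\frac7{20}+\eta}(U+V)^{\frac14}+(MUV)^{\frac38+\eta}(MU+MV)^{\frac18}\Big).
\end{multline*}
\end{lemma}

Fix a Schwartz function $W\geq0$ with $W\geq1$ on $[0,1]$, whose Fourier transform $\widehat W(y)=\int W(x)e(-xy)\,dx$ is supported in $(-1,1)$. We work with
\[
\ip FG=\sum_{n\in\mathbb Z}W(n/N)F(n)\overline{G(n)}.
\]

\begin{lemma}\label{lem:ram}
If $dd'\leq N$, then
\begin{equation}\label{eq:orth}
\ip{c_d(\cdot-a)}{c_{d'}(\cdot-a')}=1_{d=d'}\,N\widehat W(0)\,c_d(a'-a).
\end{equation}
Moreover, for $h\neq0$ and $1\leq P\leq N$,
\begin{equation}\label{eq:tails}
\sum_{d>P}\frac{|c_d(h)|}{d^2}\leq\frac{2\tau(h)}P,\qquad\sum_{d\leq P}\frac{|c_d(h)|}{d}\ll\tau(h)L.
\end{equation}
\end{lemma}

\begin{proof}
By Poisson summation, $\sum_nW(n/N)e(n\theta)$ equals $N\widehat W(0)$ if $\theta\in\mathbb Z$, and vanishes if $\theta$ has distance at least $1/N$ from $\mathbb Z$. Fractions with denominators $d,d'$ that are distinct modulo $1$ are at least $1/(dd')$ apart. This gives \eqref{eq:orth}.

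For \eqref{eq:tails}, use $|c_d(h)|\leq(d,h)\leq\sum_{s\mid(d,h)}s$ and write $d=sj$. The first sum is at most $\sum_{s\mid h}s^{-1}\sum_{j>P/s}j^{-2}$, and $\sum_{j>y}j^{-2}\leq2/y$ for all $y>0$. The second is at most $\sum_{s\mid h}\sum_{j\leq P}j^{-1}$.
\end{proof}

\section{Weighted sums over divisors}\label{sec:sums}

Let $N,P,Q$ be as in Theorem \ref{thm:2}. For each integer $|a|\leq N$, let $\lambda_a(q)$ be arbitrary weights supported on $q\leq Q$, with $|\lambda_a(q)|\leq1$. Put
\[
F_a(n)=\sum_{q\mid n-a}\lambda_a(q),\qquad\gamma_a(d)=\sum_{q\equiv0\ (\mathrm{mod}\ d)}\frac{\lambda_a(q)}q\ll\frac Ld.
\]
By \eqref{eq:ram} we have
\begin{equation}\label{eq:Fexp}
F_a(n)=\sum_{d\leq Q}\gamma_a(d)c_d(n-a).
\end{equation}
We remove the small denominators, and also the large value at $n=a$, by setting
\[
G_a(n)=\sum_{d\leq P}\gamma_a(d)c_d(n-a),\qquad H_a(n)=1_{n\neq a}F_a(n)-G_a(n).
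\]

\begin{lemma}\label{lem:corr}
Let $|a|,|a'|\leq N$ and $h=a'-a\neq0$. Then
\[
\ip{F_a}{F_{a'}}=N\widehat W(0)\sum_{d\leq Q}\gamma_a(d)\overline{\gamma_{a'}(d)}c_d(h)+O\big(N^{\frac3{20}+\eta}Q^{\frac{33}{20}}\big).
\]
\end{lemma}

\begin{proof}
Open the two divisor sums and write $q=gu$, $q'=gv$ with $(u,v)=1$. The congruences $n\equiv a\pmod{gu}$ and $n\equiv a'\pmod{gv}$ are compatible exactly when $g\mid h$. In that case they amount to
\[
n\equiv a+gu\cdot\frac hg\,\bar u\pmod{guv},
\]
where $u\bar u\equiv1\pmod v$. Put $\Psi(y)=\widehat W(y)e(ay/N)$. Poisson summation gives
\begin{equation}\label{eq:poisson}
\ip{F_a}{F_{a'}}=\sum_{g\mid h}\sum_{(u,v)=1}\lambda_a(gu)\overline{\lambda_{a'}(gv)}\frac N{guv}\sum_{l\in\mathbb Z}\Psi\Big(\frac{lN}{guv}\Big)e\Big(\frac hg\cdot\frac{l\bar u}v\Big).
\end{equation}
By \eqref{eq:ram},
\[
\frac{1_{g\mid h}}{guv}=\frac1{qq'}\sum_{d\mid(q,q')}c_d(h).
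\]
Hence the terms with $l=0$ give the stated main term.

For the remaining terms, fix $g$ and the sign of $l$. Split the variables into ranges $u\in(U/2,U]$, $v\in(V/2,V]$ and $|l|\in(M/2,M]$, where $U,V,M\geq1$ are powers of $2$. By the supports of the weights and of $\widehat W$, we may assume
\begin{equation}\label{eq:ranges}
U,V\leq2Q,\qquad M\leq\frac{2gUV}N.
\end{equation}
There are $O(\tau(h)L^3)$ pieces in all.

Let $y_0=MN/(gUV)\leq2$. On a given piece, $|l|N/(guv)=y_0w$ with $w\in[1/2,4]$. Fix a smooth function $\omega$ of compact support in $(0,\infty)$ that equals $1$ on $[1/2,4]$. Since $|a|\leq N$, the function $\omega(w)\Psi(\pm y_0w)$ and its first two derivatives are uniformly bounded. Mellin inversion therefore gives
\[
\Psi(\pm y_0w)=\int_{\mathbb R}\kappa(\xi)w^{i\xi}\,d\xi\quad(1/2\leq w\leq4),\qquad\kappa(\xi)\ll(1+|\xi|)^{-2}.
\]
This separates $u$, $v$ and $l$.

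For each $\xi$ we apply Lemma \ref{lem:BC} with $t=\pm h/g$. After the factor $N/(gUV)$ is taken out, all coefficients are bounded. Also $|t|M/(UV)\leq4$, by \eqref{eq:ranges} and $|h|\leq2N$. The piece is thus
\[
\ll\frac{N^{1+\eta/2}}{gUV}\Big((MUV)^{\frac{17}{20}}Q^{\frac14}+M(UV)^{\frac78}Q^{\frac18}\Big).
\]
Inserting the bound for $M$ in \eqref{eq:ranges}, and then those for $U$ and $V$, we find that this is
\[
\ll N^{\eta/2}\Big(N^{\frac3{20}}(UV)^{\frac7{10}}Q^{\frac14}+(UV)^{\frac78}Q^{\frac18}\Big)\ll N^{\eta/2}\Big(N^{\frac3{20}}Q^{\frac{33}{20}}+Q^{\frac{15}8}\Big).
\]
The first term dominates because $Q\leq N^{2/3}$. Summing over the pieces completes the proof.
\end{proof}

We can now show that the functions $H_a$ are nearly orthogonal.

\begin{lemma}\label{lem:gram}
Let $|a|,|a'|\leq N$ and $a\neq a'$. Then
\[
\|H_a\|^2\ll NL^3,\qquad\ip{H_a}{H_{a'}}\ll N^\eta\Big(\frac NP+N^{\frac3{20}}Q^{\frac{33}{20}}\Big).
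\]
\end{lemma}

\begin{proof}
For $m\neq0$ we have $|F_a(a+m)|\leq\tau(m)$ and $W((a+m)/N)\ll(1+|m|/N)^{-2}$. Since $\sum_{m\leq y}\tau(m)^2\ll y(\log 2y)^3$, it follows that $\|1_{n\neq a}F_a\|^2\ll NL^3$. As $P^2\leq N$, \eqref{eq:orth} gives
\[
\|G_a\|^2=N\widehat W(0)\sum_{d\leq P}|\gamma_a(d)|^2\phi(d)\ll NL^3.
\]
This proves the first bound.

Let $h=a'-a$. Since $PQ\leq N$, \eqref{eq:orth} and \eqref{eq:Fexp} show that each of $\ip{F_a}{G_{a'}}$, $\ip{G_a}{F_{a'}}$ and $\ip{G_a}{G_{a'}}$ equals
\[
N\widehat W(0)\sum_{d\leq P}\gamma_a(d)\overline{\gamma_{a'}(d)}c_d(h).
\]
So only the part $d>P$ of the main term in Lemma \ref{lem:corr} survives in $\ip{F_a-G_a}{F_{a'}-G_{a'}}$. By \eqref{eq:tails},
\[
\ip{F_a-G_a}{F_{a'}-G_{a'}}\ll\frac{NL^2\tau(h)}P+N^{\frac3{20}+\eta}Q^{\frac{33}{20}}.
\]

Finally, $H_a$ differs from $F_a-G_a$ only at $n=a$, and there by at most $Q$. By \eqref{eq:tails} we have $|F_{a'}(a)|+|G_{a'}(a)|\ll\tau(h)L^2$, and likewise with $a,a'$ interchanged. Passing to $H_a$ and $H_{a'}$ therefore changes the inner product by $O(Q\tau(h)L^2)$. This is acceptable because $Q\leq N/P$.
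\end{proof}

\section{Proofs of the theorems}\label{sec:proof}

\textbf{Proof of Theorem \ref{thm:2}:}
For $a\in\mathcal A$ and $q\leq Q$, choose $\lambda_a(q)$ of modulus $1$ so as to remove the absolute value in \eqref{eq:D}. Then $D(a)=\sum_nf(n)H_a(n)$. Let $g(n)=\overline{f(n)}/W(n/N)$ for $1\leq n\leq N$, and $g(n)=0$ otherwise. Then
\[
D(a)=\ip{H_a}g,\qquad\|g\|^2\leq\sum_n|f(n)|^2.
\]
Now \eqref{eq:main} follows from Lemmas \ref{lem:bessel} and \ref{lem:gram}. \qed

\medskip
We now return to the notation \eqref{eq:S} and write $\LL=\log X$. Theorems \ref{thm:1} and \ref{thm:3} both follow from the next lemma, which is unconditional.

\begin{lemma}\label{lem:self}
Let $0<\eps\leq1/10$, $X\geq X(\eps)$, $N\geq X^{1/2+\eps}$ and $X^{-\eps/6}\leq\delta\leq1$. Put $P=X^{\eps/2}$ and $Q=N^{17/33-\eps}$. Suppose that
\begin{equation}\label{eq:hyp}
S_\alpha(P)\leq\delta N\LL^{-3}\qquad\text{for all }|\alpha|\leq N.
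\end{equation}
Then $S_\alpha(Q)\leq\delta N$ for all but $O(\delta^{-2}\LL^5)$ integers $|\alpha|\leq N$.
\end{lemma}

\begin{proof}
Since $P\leq N^\eps$, the conditions of Theorem \ref{thm:2} hold. Take $f(n)=\Lambda(b+kn)$ for $1\leq n\leq N$. We first show that
\begin{equation}\label{eq:compare}
S_\alpha(Q)\leq D(\alpha)+O\Big(\LL^2S_\alpha(P)+\frac{\LL^2N}P\Big).
\end{equation}

Let $(r,b+k\alpha)=1$. Using $c_d(m)=\sum_{s\mid(d,m)}s\mu(d/s)$, we can write the main term in \eqref{eq:D} for the modulus $r$ and the residue $\alpha$ as
\begin{equation}\label{eq:mt}
\frac1r\sum_{\substack{d\mid r\\ d\leq P}}\sum_{s\mid d}s\mu(d/s)\Big(\frac{kN}{\phi(ks)}+E_\alpha(s)\Big).
\end{equation}
Put $\nu(d)=\mu^2(d)1_{(d,k)=1}/\phi(d)$. Then
\[
\frac{s\phi(k)}{\phi(ks)}=\prod_{p\mid s,\ p\nmid k}\frac p{p-1}=\sum_{d\mid s}\nu(d).
\]
By M\"obius inversion, the terms $kN/\phi(ks)$ in \eqref{eq:mt} contribute
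\[
\frac{kN}{\phi(k)r}\sum_{d\mid r,\ d\leq P}\nu(d)=\frac{kN}{\phi(kr)}-\frac{kN}{\phi(k)r}\sum_{d\mid r,\ d>P}\nu(d).
\]
Since $k/\phi(k)\ll\LL$, the last term summed over $r\leq Q$ is
\[
\ll N\LL^2\sum_{d>P}\frac1{d\phi(d)}\ll\frac{N\LL^2}P.
\]
For the terms $E_\alpha(s)$ in \eqref{eq:mt}, write $d=si$ and $r=sij$. Their total over $r$ is at most
\[
\sum_{\substack{s\leq P\\(s,\,b+k\alpha)=1}}|E_\alpha(s)|\sum_{i,j\leq Q}\frac1{ij}\ll\LL^2S_\alpha(P).
\]
Restoring the term $n=\alpha$ costs at most $Q\LL\leq N\LL/P$. This proves \eqref{eq:compare}.

By \eqref{eq:hyp}, the error term in \eqref{eq:compare} is at most $\delta N/2$ for large $X$. Let $\mathcal A$ be the set of $|\alpha|\leq N$ with $S_\alpha(Q)>\delta N$, so that $D(\alpha)>\delta N/2$ on $\mathcal A$. We have $\sum|f(n)|^2\leq N\LL^2$ and
\[
N^{\frac3{20}}Q^{\frac{33}{20}}=N^{1-\frac{33}{20}\eps}\leq NX^{-\eps/2}=N/P.
\]
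Theorem \ref{thm:2} with $\eta=\eps/10$ now yields
\[
|\mathcal A|\delta^2\ll\LL^5+|\mathcal A|\LL^2X^{-2\eps/5}.
\]
As $\delta^2\geq X^{-\eps/3}$, the last term can be absorbed on the left, and the lemma follows.
\end{proof}

\textbf{Proof of Theorem \ref{thm:1}:}
Choose $0<\eps\leq1/10$ with $\vartheta\leq17/33-\eps$. Take $k=1$, $b=0$, $N=X$ and $\delta=\LL^{-A}$. The Bombieri--Vinogradov theorem gives
\[
\sum_{s\leq X^{1/3}}\max_{(a,s)=1}\Big|\psi(X;s,a)-\frac X{\phi(s)}\Big|\ll_A X\LL^{-A-4}.
\]
Hence \eqref{eq:hyp} holds for large $X$, and Lemma \ref{lem:self} gives the result. \qed

\medskip
\textbf{Proof of Theorem \ref{thm:3}:}
Under GRH we have $\psi(y;q,a)=y/\phi(q)+O(X^{1/2}\LL^2)$ for $y,q\leq X$ and $(a,q)=1$. If $a=b+k\alpha$ is coprime to $s\leq P$, then it is coprime to $ks$, and
\[
E_\alpha(s)=\psi(b+kN;ks,a)-\psi(b;ks,a)-\frac{kN}{\phi(ks)}\ll X^{1/2}\LL^2.
\]
Therefore $S_\alpha(P)\ll PX^{1/2}\LL^2\leq NX^{-\eps/2}\LL^2$. This implies \eqref{eq:hyp} for large $X$, so Lemma \ref{lem:self} applies. \qed

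\medskip
\textbf{Proof of Theorem \ref{thm:4}:}
We may assume $1\leq b\leq k$. Put
\[
N=\lfloor k^{1+\eps}\rfloor,\qquad X=2k^{2+\eps},\qquad\eps_1=\eps/10.
\]
For large $k$ we have
\[
b+kN\leq X,\quad N\geq X^{\frac12+\eps_1},\quad N^{\frac{17}{33}-\eps_1}\geq2K,\quad\delta\geq X^{-\eps_1/6}.
\]
Each $a$ in the statement has the form $b+k\alpha$ with $|\alpha|\leq N$. By Theorem \ref{thm:3} with $\eps_1$ in place of $\eps$, all but $O(\delta^{-2}(\log k)^5)$ of them satisfy $S_\alpha(2K)\leq\delta N$. Fix such an $a$.

Let $\mathcal R$ be the set of $r\in(K,2K]$ coprime to $a$ for which $P(kr,a)>X$. For $r\in\mathcal R$, only proper prime powers contribute to the sum over $n$ in $E_\alpha(r)$. A prime power $p^j\neq a$ occurs for at most $\tau(p^j-a)$ values of $r$. So the total contribution of these prime powers is
\[
O\big(X^{\frac12+\frac{\eps_1}2}+K\LL\big),
\]
which is at most $\delta N$ for large $k$. Since $kN/\phi(kr)\geq N/(2K)$, we obtain
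\[
|\mathcal R|\frac N{2K}\leq S_\alpha(2K)+\delta N\leq2\delta N,
\]
that is, $|\mathcal R|\leq4\delta K$. For every other $r\in(K,2K]$ coprime to $a$ we have $kr>k^{50/33}$, and hence
\[
P(kr,a)\leq X\leq k^{2+\frac{50}{33}\eps}\leq(kr)^{\frac{33}{25}+\eps}.
\]
This completes the proof. \qed

\end{document}
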